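# A reflection principle for planar self-avoiding walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a substitute for the reflection principle for self-avoiding walk on $\mathbb Z^2$. It shows that the mean-square end-to-end distance of the uniform $n$-step walk is at least $cn/\log n$. It also shows that the number of $n$-step walks is at most $\mu^n\exp(C\log^3n)$. The best previous bounds were $cn^{2/3}$ and $\mu^n\exp(o(n^{1/3}))$. The main step is an injection between two sets of walks, whose existence follows from a planar exchange property and the invertibility of the identity plus an antisymmetric matrix.

## 1. Introduction

Let $c_n$ be the number of $n$-step self-avoiding walks from the origin of $\mathbb Z^2$, and let $\mu=\lim c_n^{1/n}$. Submultiplicativity gives $c_n\ge\mu^n$. Let $\omega=(\omega_0,\dots,\omega_n)$ be a uniformly chosen such walk. The letters $c,C$ denote positive absolute constants that may change from line to line.

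Markering [12] constructs the two-sided infinite self-avoiding walk in dimensions $d\ge5$ and proves that its distant parts decorrelate. He needs two inputs from the lace expansion (see [5]). The first is $c_n\sim A\mu^n$, which bounds below the probability that two independent walks avoid each other. The second is decay of the two-point function, which makes the walk move away from its start.

In the plane the predictions are $c_n\approx n^{11/32}\mu^n$ and $\mathbb E|\omega_n|^2\approx n^{3/2}$ [13]. The rigorous bounds on $\mathbb Z^2$ are far weaker.

### Previous results

**Displacement.** It is a long-standing problem to show that self-avoiding walk ends at least as far from its start as simple random walk does, even at the level of exponents; see [11]. The best bound on $\mathbb Z^2$ is $\mathbb E|\omega_n|^2\ge cn^{2/3}$, due to Madras [10].

On the honeycomb lattice, recent preprints [14, 15] use integrability to prove that the diameter is $n^{3/4+o(1)}$. For the end-to-end distance, [15] obtains the matching lower bound along a set of lengths of density one.

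**Counting.** The known upper bounds for $\log(c_n/\mu^n)$ on $\mathbb Z^2$ are:

- $C\sqrt n$, by Hammersley and Welsh in 1962 [4];
- $o(\sqrt n)$, by Hutchcroft [7], made explicit in [1];
- $n^{1/2-\delta}$ for infinitely many $n$, for any $\delta<1/466$, by Duminil-Copin, Ganguly, Hammond and Manolescu [2];
- $o(n^{1/3})$, by Lu in December 2026 [9].

### New results

**Theorem 1.** On $\mathbb Z^2$ and on the honeycomb lattice, for all $n\ge2$ and $R\ge0$,
$$\mathbb P\Big(\max_{k\le n}|\omega_k|>3R\Big)\le C\log n\cdot\mathbb P(|\omega_n|>R).$$
In particular,
$$\mathbb E|\omega_n|^2\ \ge\ \frac{c}{\log n}\,\mathbb E\max_{k\le n}|\omega_k|^2\ \ge\ \frac{cn}{\log n}.$$

**Theorem 2.** On $\mathbb Z^2$, for all $n\ge2$,
$$c_n\le\mu^n\exp(C\log^3n).$$

Thus two independent planar $n$-step walks meet only at the origin with probability $c_{2n}/c_n^2\ge\exp(-C\log^3n)$.

We give three consequences. The first is the only statement here that depends on the preprint [14].

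**Corollary 3.** On the honeycomb lattice, $\mathbb E|\omega_n|^2=n^{3/2+o(1)}$ as $n\to\infty$ through all integers.

**Corollary 4.** On $\mathbb Z^2$, the number $b_n$ of $n$-step bridges is at least $\mu^n\exp(-C\log^4n)$ for $n\ge2$. The same bound holds for the number of $n$-step polygons, for even $n\ge4$.

**Corollary 5.** Consider any subsequential local limit of the uniform walk on $\mathbb Z^2$, seen from a uniformly chosen time. It is a two-sided infinite self-avoiding walk. For $m\ge2$, the law of $m$ consecutive steps has relative entropy at most $C\log^3m$ with respect to the uniform $m$-step walk. The mutual information between the $m$ steps before time $0$ and the $m$ steps after it is at most $C\log^3m$.

We do not remove the logarithm in Theorem 1, reach a polynomial bound in Theorem 2, or prove that the limit in Corollary 5 is unique. The method uses planarity.

### The idea

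Reflecting a self-avoiding walk at its last highest point gives a self-avoiding walk. This is the operation behind [4] and [10]. Its weakness is that it forgets where the reflection took place, so many walks may have the same image.

Suppose, however, that a walk can be folded back at either of two places, both times towards the same side. Under suitable conditions, planarity shows that it can then be folded at both places at once. This creates a zigzag of the kind considered in [3]. So every collision produces a new available image, and linear algebra turns this into an exact injection.

Deducing a matching from a rank bound is a standard method, as in [16]. Our signs are the anticommuting signs on the hypercube used, for example, in [6]. Section 4 shares with [9] the strategy of keeping the avoidance constraint between consecutive Hammersley–Welsh bridges.

## 2. The reflection lemma

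A *path* is a finite nearest-neighbour path in $\mathbb Z^2$, with steps N, S, E, W. A *walk* is a self-avoiding path. Walks start at the origin unless they are parts of other walks. We write $\eta[i,j]$ for the part of $\eta$ between times $i$ and $j$, and $y_i$ for the *height* (second coordinate) of $\eta_i$.

A time $t$ is *vertical* if the step from $\eta_t$ to $\eta_{t+1}$ is N or S. For such $t$, let $\eta^t$ be the path obtained by exchanging N and S in all steps after time $t$. Equivalently, we reflect that part of $\eta$ in the row of $\eta_t$. These operations are commuting involutions. They preserve the length and the set of vertical times.

### 2.1 Crossing parity

For a vertex $v$, put $v^\uparrow=v+(0,\frac12)$ and $v^\downarrow=v-(0,\frac12)$. For a walk $P$ and a point $w$ of this form, let $\kappa(P,w)\in\{0,1\}$ be the parity of the number of edges of $P$ that cross the open horizontal half-line to the right of $w$.

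**Lemma 6.** Let $P$ be a walk whose endpoints have heights $b<a$.

1. Let $\Gamma$ be a path disjoint from $P$. If its heights lie in $(b,a]$, then $\kappa(P,v^\downarrow)$ is constant for $v\in\Gamma$. If they lie in $[b,a)$, then $\kappa(P,v^\uparrow)$ is constant.
2. Suppose $P$ has no vertex above height $a$, and $v\notin P$ has height $a$. Then $\kappa(P,v^\downarrow)=1$ if and only if the upper endpoint of $P$ is to the right of $v$.
3. Suppose $P$ has no vertex below height $b$, and $v\notin P$ has height $b$. Then $\kappa(P,v^\uparrow)=1$ if and only if the lower endpoint of $P$ is to the right of $v$.

*Proof.* Let $v\notin P$, and let $S$ be the set of vertices to the right of $v$ in its row. Counting the edges of $P$ with exactly one end in $S$ gives
$$\kappa(P,v^\uparrow)+\kappa(P,v^\downarrow)\equiv\#\{\text{endpoints of }P\text{ in }S\}\pmod 2.$$
This proves parts 2 and 3. It also proves the invariance in part 1 under vertical steps of $\Gamma$. A horizontal step of $\Gamma$ adds or removes only a lattice edge incident to $\Gamma$, and that edge is not in $P$. ∎

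Let $\eta$ be an $n$-step walk whose maximal height $T$ exceeds both $y_0$ and $y_n$. The *depth* of a point is $T$ minus its height. The *peak time* $\tau$ is the last time at height $T$.

The step after $\tau$ is S, so the step before $\tau$ is horizontal. The *type* $\sigma$ of $\eta$ is $1$ if that step is E, and $0$ if it is W. Consider the conditions
$$\kappa(\eta[\tau,n],\eta_i^\downarrow)=\sigma\qquad(i<\tau),\tag{1}$$
$$\kappa(\eta[0,\tau],\eta_j^\uparrow)=1-\sigma\qquad(j>\tau).\tag{2}$$
We call $\eta$ *ordered to depth $D$* if (1) and (2) hold for all such vertices of depth at most $D$. For $\sigma=1$, this says that near the top the past lies to the left of the future.

**Lemma 7.** Condition (1) holds if $\eta[i,\tau]$ lies strictly above height $y_n$. Condition (2) holds if $\eta[\tau,j]$ lies strictly above height $y_0$.

*Proof.* By Lemma 6(1), it suffices to treat $i=\tau-1$ and $j=\tau+1$. The first case is Lemma 6(2). For the second,
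$$\kappa(\eta[0,\tau],\eta_{\tau+1}^\uparrow)=\kappa(\eta[0,\tau-1],\eta_\tau^\downarrow).$$
By Lemma 6(2), this is $1$ exactly when $\eta_{\tau-1}$ is to the right of $\eta_\tau$. ∎

### 2.2 Statement

**Proposition 8 (reflection lemma).** Let $r,s\ge1$ be integers and let $\sigma\in\{0,1\}$. Let $X$ be a finite set of walks, each of which satisfies:

- **(a)** $r\le T<r+s$;
- **(b)** both endpoints have depth at least $4s-3$;
- **(c)** it has type $\sigma$ and is ordered to depth $2s-2$.

For $\eta\in X$, let $\mathcal E(\eta)$ be the set of vertical times $t\le\tau$ such that:

- **(i)** $y_t\ge r$, and $y_t\ge y_i$ for all $i\le t$;
- **(ii)** every vertex of $\eta[t,\tau]$ has depth at most $2s-2$;
- **(iii)** $\eta^t$ is self-avoiding.

Then one can choose $t(\eta)\in\mathcal E(\eta)$ so that the map $\eta\mapsto\eta^{t(\eta)}$ is injective on $X$.

We record a consequence of (a) and (i). For $t\in\mathcal E(\eta)$, all heights of $\eta^t$ from time $t$ on are at least
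$$2y_t-T\ \ge\ T-(2s-2).\tag{3}$$

For the proof, let $\mathcal L(\eta)$ be the set of non-final times $u$ such that $y_j<y_u$ for all $j>u$. These times are vertical. The path $\eta^\tau$ is self-avoiding, since its reflected part lies strictly above height $T$. Hence
$$\mathcal E(\eta)\cap\mathcal L(\eta)=\{\tau\}.\tag{4}$$

### 2.3 The exchange property

**Lemma 9.** Let $\eta,\eta'\in X$, $t\in\mathcal E(\eta)$ and $u\in\mathcal L(\eta')$. Suppose that $t<u$ and $\eta^t=(\eta')^u$. Then $t\in\mathcal E(\eta')$, $u\in\mathcal L(\eta)$, and $(\eta')^t=\eta^u$.

*Proof.* The last identity holds because the reflections commute. The walks $\eta$ and $\eta'$ have the same length $n$. They have the same steps before time $t$ and after time $u$, and their middle parts are mirror images. In particular $u\in\mathcal L(\eta)$, and $t$ satisfies (i) for $\eta'$.

The peak times $\tau$ of $\eta$ and $\tau'$ of $\eta'$ therefore lie in $[t,u]$. Put $Q=\eta[t,u]$, and let $a$ and $b$ be the heights of $\eta_t$ and $\eta_u$. The maximal height of $Q$ is $T=T(\eta)$, attained at $\eta_\tau$. Let $F$ be its minimal height, which is attained at $\eta_{\tau'}$. The maximal height of $\eta'$ is $2a-F$.

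Since $a\ge r$, condition (a) for the two walks gives $T-a\le s-1$ and $a-F\le s-1$. Thus
$$T-F\le2s-2.\tag{5}$$
This proves (ii) for $\eta'$.

It remains to prove that $\zeta=\eta^u=(\eta')^t$ is self-avoiding. The part $\zeta[0,u]$ equals $\eta[0,u]$. The part $\zeta[t,n]$ is the mirror image of $\eta'[t,n]$ in row $a$. Both are self-avoiding. So any self-intersection has the form
$$v=\zeta_i=\zeta_j,\qquad i<t,\quad j>u.$$
Suppose there is one. The path $\zeta$ has heights at most $a$ before time $t$, and heights greater than $b$ after time $u$. So the height of $v$ lies in $(b,a]$, and $F\le b<a\le T$.

Define three subwalks of $Q$:
$$Q_1=\eta[\tau,u],\qquad Q_2=\eta[t,\tau'],\qquad Q_3=\text{the part of }\eta\text{ between }\tau\text{ and }\tau'.$$

*Two parities at $v$.* By (5), the vertex $v=\eta_i$ has depth at most $2s-2$ in $\eta$, so (1) applies. The part $\eta[u,n]$ has no vertex above height $b$, so it does not contribute. Hence
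$$\kappa(Q_1,v^\downarrow)=\sigma.\tag{6}$$

Similarly, $\eta'_j$ is the mirror image of $v$ and has depth at most $2s-2$ in $\eta'$, so (2) applies. Its height is at least $a$, so $\eta'[0,t]$ does not contribute. Reflecting in row $a$ gives
$$\kappa(Q_2,v^\downarrow)=1-\sigma.\tag{7}$$

*Moving up from $v$.* By (b) and (5), the final height of $\zeta$ is at least $2b-T+4s-3>T$. Follow $\zeta$ forwards from time $j$ until it first has height $T$, at a vertex $v_+$. This path avoids $Q$ and has heights in $(b,T]$. By Lemma 6(1) and 6(2),
$$\kappa(Q_1,v^\downarrow)=\kappa(Q_1,v_+^\downarrow)=\kappa(Q_3,v_+^\downarrow)=\kappa(Q_3,v^\downarrow).$$

*Moving down from $v$.* By (b) and (5), the initial height of $\zeta$ is less than $F$. Follow $\zeta$ backwards from time $i$ until it first has height $F$, at a vertex $v_-$. This path avoids $Q$. Before its last step, which goes down, it has heights in $(F,a]$. By Lemma 6(1) and 6(3),
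$$\kappa(Q_2,v^\downarrow)=\kappa(Q_2,v_-^\uparrow)=\kappa(Q_3,v_-^\uparrow)=\kappa(Q_3,v^\downarrow).$$

The last two displays contradict (6) and (7). ∎

### 2.4 Proof of Proposition 8

Let $\varepsilon(\eta,t)=-1$ if the last vertical step of $\eta[0,t]$ is S. Let $\varepsilon(\eta,t)=1$ otherwise, including when there is no vertical step. Let $(e_\gamma)$ be orthonormal vectors indexed by paths. For $\lambda>1$ and $\eta\in X$, define
$$f_\eta=\sum_{t\in\mathcal E(\eta)}\varepsilon(\eta,t)\,\lambda^{-t}e_{\eta^t},\qquad g_\eta=\sum_{u\in\mathcal L(\eta)}\varepsilon(\eta,u)\,\lambda^{u}e_{\eta^u}.$$
Consider the $X\times X$ matrix
$$G(\eta,\eta')=\langle f_\eta,g_{\eta'}\rangle=\sum_{\substack{t\in\mathcal E(\eta),\ u\in\mathcal L(\eta')\\ \eta^t=(\eta')^u}}\varepsilon(\eta,t)\,\varepsilon(\eta',u)\,\lambda^{u-t}.$$
We split the sum into three parts.

- A term with $t=u$ forces $\eta=\eta'$. By (4), these terms form the identity matrix $I$.
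- The terms with $t>u$ form a matrix $K_\lambda$ that tends to $0$ as $\lambda\to\infty$.
- The terms with $t<u$ form a matrix $A_\lambda$.

We claim that $A_\lambda$ is antisymmetric. By Lemma 9, a pair $t<u$ contributes to the entry $(\eta,\eta')$ if and only if it contributes to $(\eta',\eta)$. The two walks agree up to time $t$, so $\varepsilon(\eta',t)=\varepsilon(\eta,t)$. Since $t$ is vertical, the last vertical step before time $u$ lies in the mirrored middle part, so $\varepsilon(\eta',u)=-\varepsilon(\eta,u)$. The two contributions therefore have opposite signs, which proves the claim.

Choose $\lambda$ so large that $K_\lambda$ has operator norm at most $\frac12$. For every real vector $x$,
$$x^{\mathsf T}Gx=x^{\mathsf T}(I+K_\lambda)x\ge\tfrac12|x|^2.$$
So $G$ is invertible, and the vectors $f_\eta$ are linearly independent.

The matrix with rows $f_\eta$ thus has a nonzero $|X|\times|X|$ minor. A nonzero term in the expansion of this determinant assigns to each $\eta$ a different path in the support of $f_\eta$. This is the required injection. ∎

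### 2.5 A partition into scales

Put $r_1=1$, $s_k=\lceil r_k/4\rceil$ and $r_{k+1}=r_k+s_k$. The integer intervals $I_k=[r_k,r_k+s_k)$ partition the positive integers. They satisfy
$$r_k\ge4s_k-3>2s_k-2,\qquad I_k\subset[r_k,\tfrac54r_k).$$
At most $C\log(2m)$ of them meet $[1,m]$.

## 3. Displacement

We realise the honeycomb lattice as the subgraph of $\mathbb Z^2$ containing all vertical edges, and the horizontal edges $\{(x,y),(x+1,y)\}$ with $x+y$ even. This subgraph is invariant under reflection in every row. So $\eta\mapsto\eta^t$ maps honeycomb paths to honeycomb paths. In the regular embedding with unit edges, consecutive rows are at distance $\sqrt3/2$.

On either lattice, *time reversal* means reading a walk backwards and translating its new start to the origin. On the honeycomb lattice, for odd length, we also apply $x\mapsto-x$. This is an involution on the set of $n$-step walks.

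**Proposition 10.** On either lattice, for $n\ge2$ and real $R\ge0$,
$$\mathbb P\Big(\max_k y_k>2R\Big)\le C\log n\cdot\mathbb P(y_n>R).$$

*Proof.* Replacing $R$ by $\lfloor R\rfloor$, we may assume that $R$ is an integer. Let $Y$ be the set of $n$-step walks with $y_n>R$. Let $\mathcal D$ be the set of those with
$$|y_n|\le R\qquad\text{and}\qquad T>R+\max(y_0,y_n).$$
A walk with $T>2R$ either lies in $\mathcal D$ or has $|y_n|>R$. By symmetry, it suffices to prove $|\mathcal D|\le C\log n\,|Y|$.

For $\eta\in\mathcal D$, let $p$ be the last time before $\tau$ at height $R$. Let $q$ be the first time at height $y_n+R$ after the first visit to height $T$. Put
$$\alpha=T-\max_{i\le p}y_i,\qquad\alpha'=T-\max_{j\ge q}y_j.$$
Time reversal preserves $\mathcal D$ and exchanges $\alpha$ with $\alpha'$. At the cost of a factor $2$, we consider only walks with $\alpha\le\alpha'$.

Give such a walk the label $0$ if $\alpha=0$. Otherwise give it the label $(k,\sigma)$, where $\alpha\in I_k$ and $\sigma$ is its type. There are at most $C\log n$ labels. We inject the walks with each given label into $Y$.

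*Label $(k,\sigma)$.* Fix also the initial part $\pi=\eta[0,p]$, and let $M\ge R$ be its maximal height. Let $X$ be the resulting set of walks. We check the hypotheses of Proposition 8 with $r=M+r_k$ and $s=s_k$.

Condition (a) holds because $T=M+\alpha$. Condition (b) holds because both endpoints have depth at least $\alpha\ge4s-3$.

For (c), a vertex of depth at most $2s-2$ has its time in $(p,q)$, because $2s-2<\alpha\le\alpha'$. At times in $(p,\tau]$ the height exceeds $R\ge y_n$. At times in $[\tau,q)$ it exceeds $y_n+R\ge y_0$. So Lemma 7 gives (c).

We obtain an injection $\eta\mapsto\eta^t$ on $X$. By (ii), $t>p$. By (3), the reflected part has heights at least $T-(2s-2)>M\ge R$. So the image begins with $\pi$ and then stays strictly above height $R$.

The image therefore lies in $Y$. It also determines $\pi$, as its part up to the last visit to height $R$. The injections for different $\pi$ thus have disjoint ranges, and they combine into one injection.

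*Label $0$.* Use $\eta\mapsto\eta^\tau$. As before, the image lies in $Y$ and determines $\pi=\eta[0,p]$. Now $T$ is the maximal height of $\pi$, and $\tau$ is the last time at which the image has height $T$. So the map is injective. ∎

*Proof of Theorem 1.* On $\mathbb Z^2$, if $\max_k|\omega_k|>3R$, then the walk advances more than $2R$ in one of the four coordinate directions. Apply Proposition 10 and symmetry.

On the honeycomb lattice, the walk advances more than $3R$ rows in one of the six directions perpendicular to edges. These directions are equivalent under symmetries fixing the origin. Apply Proposition 10 with $3R/2$ in place of $R$, and note that $y_n>3R/2$ implies $|\omega_n|>R$.

Integrating the tail inequality against $R\,dR$ gives the comparison of second moments. Finally, $\max_k|\omega_k|\ge c\sqrt n$, because the walk visits $n+1$ distinct vertices. ∎

*Proof of Corollary 3.* It is proved in [14] that, for all $\epsilon,K>0$, the diameter of the uniform $n$-step honeycomb walk lies in $[n^{3/4-\epsilon},n^{3/4+\epsilon}]$ with probability $1-O(n^{-K})$. The diameter is at most $n$, so $\mathbb E\max_k|\omega_k|^2=n^{3/2+o(1)}$. This bounds $\mathbb E|\omega_n|^2$ above, and Theorem 1 gives the matching lower bound. ∎

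## 4. Counting

A *bridge* is a walk of some length $m\ge0$ with $0<y_i\le y_m$ for $1\le i\le m$. Its *height* is $h=y_m$. A nonempty bridge is *irreducible* if it is not a concatenation of two nonempty bridges. Every bridge factors uniquely into irreducible ones, and every concatenation of bridges is a bridge. Kesten's relation [8] states that
$$\sum_{\xi\text{ irreducible}}\mu^{-|\xi|}=1,$$
where $|\xi|$ is the length. Since $1\le\mu\le3$, Theorem 2 is the case $z=1/\mu$ of the next statement.

**Proposition 11.** Let $n\ge2$ and $\frac13\le z\le1$. Suppose that
$$\sum_{\xi\text{ irreducible},\ |\xi|\le n+4}z^{|\xi|}\le1.\tag{8}$$
Then $c_nz^n\le\exp(C\log^3n)$.

Fix such $n$ and $z$. The *mass* of a set of walks, or of tuples of walks, is the sum of $z^{\text{total length}}$ over the set. A bar denotes the exchange of N and S, and juxtaposition denotes concatenation.

### 4.1 Reduction to chains

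We recall the decomposition of [4]; see also [11, Section 3.1]. A *half-plane walk* has $y_i>0$ for all $i\ge1$. Let $H$ be the mass of half-plane walks of length at most $n+1$. Cut an $n$-step walk at its last lowest point, reverse the first part, and prefix a step N to that part. This gives
$$c_nz^n\le z^{-1}H^2.\tag{9}$$

Next cut a half-plane walk at its last highest point, then at the last lowest point of the remainder, and so on. Reflect the descending parts. The result is a sequence of bridges $\beta_1,\beta_2,\dots$ with strictly decreasing heights, and it determines the walk. Each $\beta_i\bar\beta_{i+1}$ is self-avoiding, because up to reflection it is part of the original walk.

For an integer $R\ge1$, an *$R$-chain* is a possibly empty sequence of bridges $(\beta_1,\dots,\beta_m)$ such that:

- the total length is at most $n+1$;
- the heights are strictly decreasing and lie in $[R,\frac54R)$;
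- each $\beta_i\bar\beta_{i+1}$ is self-avoiding.

Let $Z(R)$ be the mass of $R$-chains. Grouping the bridges by the interval $I_k$ containing their height gives
$$H\le\prod_{k:\ r_k\le n+1}Z(r_k).\tag{10}$$
The product has $O(\log n)$ factors. By (9) and (10), it suffices to prove
$$Z(R)\le\exp\big(C\log^2(2R)\big).\tag{11}$$

### 4.2 A renewal bound

Fix $R$. Let $U$ be the mass of bridges of height at most $2R+1$ and length at most $n+4$. Let
$$W=\sum_\xi h(\xi)\,z^{|\xi|},$$
summed over irreducible bridges of height at most $2R$ and length at most $n+4$. We claim that
$$U\le2R+2,\qquad UW\le4R+1.\tag{12}$$

To see this, concatenate independent irreducible bridges of length at most $n+4$. At each stage choose $\xi$ with probability $z^{|\xi|}$, and stop with the remaining probability. This is possible by (8).

By unique factorisation, $U$ is at most the expected number of partial concatenations of height at most $2R+1$. Their heights are distinct, which gives the first bound.

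Similarly, $UW$ is at most the expected sum of the heights of those pieces that start at height at most $2R+1$ and have height at most $2R$. These pieces occupy height intervals with disjoint interiors inside $[0,4R+1]$. This gives the second bound.

### 4.3 Junctions

A *splitting* of a bridge $\beta$ is a factorisation $\beta=\varphi\,\xi\,\psi$ into bridges, where $\xi$ is irreducible and $h(\varphi),h(\psi)<R$.

Suppose that $h(\beta)\in[R,\frac54R)$. There are at least $R/2$ integers $j$ with $h(\beta)-R<j\le R$. For each of them, the irreducible factor spanning the heights $j-1$ to $j$ defines a splitting. A factor $\xi$ arises from at most $h(\xi)$ values of $j$. Hence
$$1\le\sum_{\text{splittings of }\beta}\frac{2h(\xi)}R.\tag{13}$$

A *junction* is a pair $(\psi,\varphi)$ that occurs as $(\psi_i,\varphi_{i+1})$ for some splittings of two consecutive bridges in some $R$-chain. Let $J$ be the mass of the set of junctions. The trivial bound is $J\le U^2$. The reflection lemma replaces one factor $U$ by a logarithm.

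**Lemma 12.** $J\le CU\log(2R)$.

*Proof.* Junctions with $\psi$ empty have mass at most $U$. Suppose $\psi$ is nonempty. Its last step is horizontal, since it is the step into the peak of $\beta_i\bar\beta_{i+1}$. Replace this step $e$ by the three steps N, $e$, S, both in $\psi\bar\varphi$ and in $\beta_i\bar\beta_{i+1}$. This gives a walk $\gamma$ inside a walk $\tilde\gamma$, with the following properties.

1. The length of $\gamma$ is at most $n+3$. Its top row contains exactly two of its vertices, which are consecutive.
2. Its initial and final depths $d_0,d_1$ lie in $[1,R]$. Before the top edge its depth is at most $d_0$, and after the top edge it is at most $d_1$.
3. The part of $\tilde\gamma$ before $\gamma$ has depth at least $d_0$, and the part after $\gamma$ has depth at least $d_1$. Both endpoints of $\tilde\gamma$ have depth greater than $R$.

The walk $\gamma$ determines the junction. Let $\mathcal G$ be the set of all walks $\gamma$ that satisfy properties 1–3 for some extension $\tilde\gamma$. Then $J\le U+z^{-2}\operatorname{mass}(\mathcal G)$.

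The set $\mathcal G$ is invariant under time reversal. At the cost of a factor $2$, assume $d_0\le d_1$. Divide these walks into at most $C\log(2R)$ classes, according to their type and the interval $I_k$ containing $d_0$. It suffices to show that each class $X$ has mass at most $U/z$.

We apply Proposition 8 with $r=r_k$ and $s=s_k$. Conditions (a) and (b) hold because $T=d_0\in I_k$ and $d_1\ge d_0$.

For (c), all of $\gamma$ lies strictly above both endpoints of $\tilde\gamma$. By Lemma 7, the vertices of $\gamma$ satisfy (1) and (2) for the walk $\tilde\gamma$. For vertices of depth at most $2s-2<d_0$, the added parts of $\tilde\gamma$ do not meet the half-lines in (1) and (2). So $\gamma$ is ordered to depth $2s-2$.

We obtain an injection $\gamma\mapsto\gamma^t$ on $X$. Let $m=|\gamma|$, and write $y_i$ for the heights of $\gamma$. Up to time $t$, the image has heights in $[0,y_t]$, by property 2 and (i). From time $t$ on, its heights are positive by (3).

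By (ii) and property 2, the minimal height of $\gamma[t,m]$ is $y_m$. So the image attains its maximal height at its endpoint, and this height is
$$2y_t-y_m\le d_0+d_1\le2R.$$
Prefixing a step N turns the image into a bridge of height at most $2R+1$ and length at most $n+4$. Hence $\operatorname{mass}(X)\le U/z$. ∎

### 4.4 Summing over chains

Consider $R$-chains with $m\ge1$ bridges, and insert (13) for each bridge. A chain together with its splittings is determined by the list
$$\varphi_1,\ \xi_1,\ (\psi_1,\varphi_2),\ \xi_2,\ \dots,\ (\psi_{m-1},\varphi_m),\ \xi_m,\ \psi_m.$$

Let the entries of this list vary independently. The first and last range over the bridges counted by $U$. Each pair ranges over junctions. Each $\xi_i$ ranges over the irreducible bridges counted by $W$, with the extra weight $2h(\xi_i)/R$. The total weight of all lists is
$$U^2\Big(\frac{2W}R\Big)^mJ^{m-1}\le40R\,w^{m-1},\qquad w=C\log(2R),$$
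by (12) and Lemma 12.

If this total is nonzero, normalise it to a product probability measure. A list can come from a chain only if the numbers $h(\varphi_i)+h(\xi_i)+h(\psi_i)$ are strictly decreasing in $i$.

For even $i$ with $2\le i\le m-1$, these numbers depend on disjoint sets of entries, and they are independent and identically distributed. There are $\lfloor(m-1)/2\rfloor$ of them. So they are strictly decreasing with probability at most $1/\lfloor(m-1)/2\rfloor!$. Therefore
$$Z(R)\le1+40R\sum_{m\ge1}\frac{w^{m-1}}{\lfloor(m-1)/2\rfloor!}=1+40R(1+w)e^{w^2}.$$
This proves (11), and with it Proposition 11 and Theorem 2. ∎

## 5. Bridges, polygons and the infinite walk

*Proof of Corollary 4.* Let $\ell\ge6$, and choose $z$ so that (8) holds with equality for $n=\ell-4$. Kesten's relation gives $z\ge1/\mu$, and the one-step bridge gives $z\le1$. Proposition 11 and $c_n\ge\mu^n$ imply
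$$(z\mu)^{2\ell}\le\exp(C\log^3\ell).$$

For this $z$, the renewal process of Section 4.2 never stops, and its pieces have length at most $\ell$. So some partial concatenation has length in $(\ell,2\ell]$. It follows that $b_mz^m\ge1/\ell$ for some $m\in(\ell,2\ell]$. For this $m$,
$$b_m\ge\mu^m\exp(-C\log^3\ell).$$

Given $N\ge12$, take $\ell=\lfloor N/2\rfloor$. Then $0\le N-m<N/2$, and concatenation gives $b_N\ge b_mb_{N-m}$. Repeat the argument with $N-m$. After $O(\log N)$ repetitions the remaining length is below $12$, which gives $b_N\ge\mu^N\exp(-C\log^4N)$.

By [11, Theorem 3.2.4], the number of $(2m+1)$-step walks from the origin to a given neighbour is at least $cm^{-C}b_m^2$. Closing such a walk gives a polygon of length $2m+2$. Each polygon, up to translation, arises at most $2m+2$ times. The polygon bound follows. ∎

*Proof of Corollary 5.* The steps of any such limit form a stationary sequence. Let $\mathsf H_m$ be the Shannon entropy of $m$ consecutive steps. We show that $\mathsf H_m\ge m\log\mu$.

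For each of the $m$ possible offsets, cut the uniform $n$-step walk into blocks of $m$ steps, leaving at most $2m$ steps over. Apply subadditivity of entropy, sum over the offsets, and use concavity. This gives
$$mn\log\mu\le m\log c_n\le(n-m+1)\,\mathsf H(\nu_{n,m})+2m^2\log4,$$
where $\nu_{n,m}$ is the law of a uniformly placed block of $m$ steps. Divide by $n$ and pass to the limit along the subsequence to obtain the claim.

With Theorem 2, we have
$$m\log\mu\le\mathsf H_m\le\log c_m\le m\log\mu+C\log^3m.$$
The relative entropy in the statement equals $\log c_m-\mathsf H_m$, and the mutual information equals $2\mathsf H_m-\mathsf H_{2m}$. Both are $O(\log^3m)$. ∎
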